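\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\glob}{\mathrm{glob}}
\newcommand{\vn}[3]{\big\Vert\{#1\}\big\Vert_{L^{#2}(\ell^{2};#3)}}
\newcommand{\fg}{\Vert f\Vert_{L^{p}(\sigma)}\Vert g\Vert_{L^{p'}(\omega)}}

\begin{document}

\title[A short proof of the Hyt\"onen-Vuorinen $L^p$ conjecture]{A short proof
of the Hyt\"onen-Vuorinen $L^{p}$ conjecture for the Hilbert transform, with no
side condition, when $1<p<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

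\begin{abstract}
Let $1<p<\infty$, and let $\sigma$ and $\omega$ be locally finite positive Borel
measures on $\R$. We give a short proof that the Hilbert transform satisfies
\[
\Vert H_\sigma f\Vert_{L^p(\omega)}\lesssim\Vert f\Vert_{L^p(\sigma)}
\]
(1) \emph{if and only if} the global quadratic interval testing conditions
hold,\newline
(2) when the measures have no atom in common, \emph{if and only if} the local
quadratic interval testing conditions hold.

This contains the two characterizations of Sawyer and Wick, which assume
$\frac43<p<4$, no common atoms, and extended energy conditions. We replace the
dyadic grid by a grid of Whitney intervals built around medians of the two
measures. The proof uses no random grids, no energy conditions and no recursion
for the stopping form, and it does not rely on the known case $p=2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

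The $L^p$ theory of the Hilbert transform begins with M.~Riesz \cite{Rie}, and
its one weight version was completed in 1973 by R.~Hunt, B.~Muckenhoupt and
R.~L.~Wheeden \cite{HuMuWh}. For two weights, a real variable characterization
came much later, and only for $p=2$. Building on the work of F.~Nazarov, S.~Treil
and A.~Volberg \cite{NTV}, it was obtained in 2014 by M.~Lacey, E.~Sawyer,
C.-Y.~Shen and I.~Uriarte-Tuero \cite{LaSaShUr} and M.~Lacey \cite{Lac} for
measures with no common atom, and then by T.~Hyt\"onen \cite{Hyt} for all
measures. These proofs combine random dyadic grids, energy stopping times, two
weight inequalities for Poisson integrals, and a recursive estimate of the
stopping form.

For $p\neq2$, T.~Hyt\"onen and E.~Vuorinen \cite{HyVu} proposed two
characterizations in which one tests on sequences of intervals and measures the
result in $L^p(\ell^2)$. Conditions of this kind had been shown by Vuorinen
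\cite{Vuo} to govern dyadic shifts. The closest earlier result on the Hilbert
transform is due to E.~Sawyer and B.~Wick \cite{SaWi}. Their theorems give both
characterizations when $\frac43<p<4$, the measures have no common atom, and two
`extended energy' characteristics are finite. Their argument follows the $L^2$
proof and adds an iterated corona construction and a comparison principle for
martingales.

Here we prove these theorems by a much shorter argument, which needs none of the
three restrictions. The only outside results used are the classical inequalities
of Marcinkiewicz-Zygmund, Fefferman-Stein, Burkholder and Khintchine.

We begin with the definitions, keeping the notation of \cite{SaWi}. Write
$|E|_\mu=\mu(E)$, let $\ell(I)$ be the length of an interval $I$, and put
\[
\vn{h_i}{p}{\mu}\equiv\Big\Vert\Big(\sum_i|h_i|^2\Big)^{\frac12}\Big\Vert_{L^p(\mu)}
\]
for a countable family of functions. As usual $H_\sigma f(x)=\int
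\frac{f(y)}{y-x}d\sigma(y)$ is understood through truncations. Fix a constant
$C_0$ and Borel functions $\eta_{\varepsilon,R}$, $0<\varepsilon<R<\infty$, with
\begin{equation}\label{eta}
\one_{(\varepsilon,R)}(t)\le\eta_{\varepsilon,R}(t)\le
\min\Big\{1,\frac{C_0t}{\varepsilon},\frac{C_0R}{t}\Big\},\qquad t>0 .
\end{equation}
The sharp, smooth and tangent line truncations are all of this type. Let
$H^{\varepsilon,R}_\sigma$ have the kernel
$k_{\varepsilon,R}(x,y)=\eta_{\varepsilon,R}(|x-y|)/(y-x)$, taken to be zero
for $x=y$. In the definitions below, inequalities involving $H_\sigma$ are
required of $H_\sigma^{\varepsilon,R}$ uniformly in $\varepsilon$ and $R$. In
particular $\mathfrak N_{H,p}(\sigma,\omega)$ is the least constant with
\begin{equation}\label{norm}
\Vert H_\sigma f\Vert_{L^p(\omega)}\le\mathfrak N_{H,p}(\sigma,\omega)\,
\Vert f\Vert_{L^p(\sigma)}
\end{equation}
for bounded $f$ of compact support. The proof shows that testing for one family
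\eqref{eta} gives \eqref{norm} for every such family. Implied constants depend
only on $p$ and $C_0$.

\subsection{Quadratic testing conditions}

The local and global quadratic testing characteristics are the least constants in
\begin{align}
\vn{a_i\one_{I_i}H_\sigma\one_{I_i}}{p}{\omega}
&\le\T^{\ell^2,\loc}_{H,p}(\sigma,\omega)\,\vn{a_i\one_{I_i}}{p}{\sigma},
\label{loc}\\
\vn{a_iH_\sigma\one_{I_i}}{p}{\omega}
&\le\T^{\ell^2,\glob}_{H,p}(\sigma,\omega)\,\vn{a_i\one_{I_i}}{p}{\sigma},
\label{glob}
\end{align}
for arbitrary numbers $a_i$ and bounded intervals $I_i$. It makes no difference
whether we admit only intervals $[a,b)$ or all bounded intervals, single points
included. Indeed, the truncated kernels are bounded, so for finite families we
can pass to limits by dominated convergence. The dual of a condition is obtained
by exchanging $(\sigma,p)$ with $(\omega,p')$. We abbreviate
\[
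\T^{\loc}\equiv\T^{\ell^2,\loc}_{H,p}(\sigma,\omega)+\T^{\ell^2,\loc}_{H,p'}(\omega,\sigma),
\qquad
\T^{\glob}\equiv\T^{\ell^2,\glob}_{H,p}(\sigma,\omega)+\T^{\ell^2,\glob}_{H,p'}(\omega,\sigma).
\]

\subsection{Muckenhoupt and weak boundedness conditions}

The following conditions appear in the second theorem of \cite{SaWi}. For us
they will be conclusions. With $c_i$ the center of $I_i$, the quadratic
Muckenhoupt characteristic is the least constant in
\begin{equation}\label{muck}
\Big\Vert\Big\{\one_{I_i}\int_{\R\setminus I_i}\frac{f_i(y)}{|y-c_i|}d\sigma(y)\Big\}
\Big\Vert_{L^p(\ell^2;\omega)}
\le\mathcal A_p^{\ell^2,\glob}(\sigma,\omega)\,\vn{f_i}{p}{\sigma}.
\end{equation}
Allowing only $f_i$ supported in $3I_i\setminus I_i$ gives the smaller triple
characteristic $A_p^{\ell^2,\mathrm{trip}}(\sigma,\omega)$. The scalar tailed
characteristic is
\[
\mathcal A_p(\sigma,\omega)\equiv\sup_I|I|_\sigma^{\frac1{p'}}
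\Big(\int_\R\frac{d\omega(x)}{(\ell(I)+\dist(x,I))^p}\Big)^{\frac1p}.
\]
Finally, $\mathcal{WBP}^{\ell^2}_{H,p}(\sigma,\omega)$ is the least constant in
\[
\sum_i\big|a_ib_i\langle H_\sigma\one_{I_i},\one_{J_i}\rangle_\omega\big|
\le\mathcal{WBP}^{\ell^2}_{H,p}(\sigma,\omega)\,
\vn{a_i\one_{I_i}}{p}{\sigma}\vn{b_i\one_{J_i}}{p'}{\omega},
\]
where $I_i$ and $J_i$ are adjacent intervals of comparable length.

\subsection{Main theorems}

\begin{theorem}[global testing]\label{main glob}
Let $1<p<\infty$, and let $\sigma,\omega$ be locally finite positive Borel
measures on $\R$. Then
\[
\mathfrak N_{H,p}(\sigma,\omega)\approx
\T^{\ell^2,\glob}_{H,p}(\sigma,\omega)+\T^{\ell^2,\glob}_{H,p'}(\omega,\sigma).
\]
\end{theorem}

\begin{theorem}[local testing]\label{main}
If in addition $\sigma$ and $\omega$ have no common atom, then
\[
\mathfrak N_{H,p}(\sigma,\omega)\approx
\T^{\ell^2,\loc}_{H,p}(\sigma,\omega)+\T^{\ell^2,\loc}_{H,p'}(\omega,\sigma).
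\]
Moreover the characteristics $\mathcal A_p^{\ell^2,\glob}$,
$A_p^{\ell^2,\mathrm{trip}}$, $\mathcal A_p$, $\mathcal{WBP}^{\ell^2}_{H,p}$ and
their duals are all at most a constant times the right hand side.
\end{theorem}

Theorems \ref{main glob} and \ref{main} contain \cite[Theorem 5]{SaWi} and
\cite[Theorem 7]{SaWi} respectively. The upper bounds stated there are ours with
further nonnegative terms added, and the last sentence of Theorem \ref{main}
gives the necessity of the additional conditions in \cite[Theorem 7]{SaWi}.

We prove the two theorems together. \emph{From now on $\T$ stands for
$\T^{\glob}$ in the setting of Theorem \ref{main glob}, and for $\T^{\loc}$ in
the setting of Theorem \ref{main}.} In both cases \eqref{loc} and its dual hold
with constant $\T$.

\subsection{Guide for the reader}

The hard terms in the earlier proofs involve functions $u=H_\sigma\one_E$ on an
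interval $Q$ disjoint from $E$. In a fixed dyadic grid, the $\omega$-martingale
differences of $u$ need not decay as one descends from $Q$. Two observations
remove the difficulty.

\begin{enumerate}
\item \emph{The grid can be chosen to produce decay.} The function $u$ is
monotone on $Q$, so its value at an $\omega$-median of $Q$ is at most twice the
$\omega$-average of $|u|$ in size. We take the children of $Q$ to be Whitney
intervals relative to the endpoints of $Q$ and to medians of both measures.
The oscillation of $u$ on the $n$th generation is then bounded \emph{pointwise}
by a multiple of $4^{-n}(|u|+M_\omega u)$; see Lemma \ref{decay}. The price is
that $Q$ has infinitely many children. Their interactions are controlled by a
Hardy inequality, Lemma \ref{hardy}.

\item \emph{One can stop on the square function of $f$ instead of on energy.} The
far and stopping forms of \cite{SaWi} then merge into a single sum, whose
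coefficients are square summable at every point; see \eqref{d bound}. Local
testing applies to this sum directly.
\end{enumerate}

Several ingredients are borrowed. The use of square functions to bring in
quadratic testing follows \cite{Vuo,HyVu,SaWi}. The splitting into paraproduct
and stopping forms comes from \cite{NTV}. Monotonicity of $u$ is central to
\cite{LaSaUr,LaSaShUr}, and \cite{LaSaUr} already cuts an interval at its
$\omega$-median in proving that the energy condition is necessary. The weighted
Hardy inequality \cite{Muc} is a standard tool for adjacent intervals, see
\cite{Hyt}. Grids on the line adapted to one measure appear in \cite{MMNO}, and
stopping at level sets of a square function is classical \cite{BuGu}. To our
knowledge, the grid in (1) and the use made of it in (1) and (2) are new.

\section{Necessity of testing conditions}\label{nec}

\subsection{Necessity of quadratic testing}

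By the theorem of Marcinkiewicz and Zygmund \cite{MaZy}, a bounded linear
operator from $L^p(\sigma)$ to $L^p(\omega)$ acts from $L^p(\ell^2;\sigma)$ to
$L^p(\ell^2;\omega)$ with the same norm. Applying this to
$H^{\varepsilon,R}_\sigma$, and with exponent $p'$ to its adjoint
$-H^{\varepsilon,R}_\omega$, we get
\[
\T^{\loc}\le\T^{\glob}\le2\,\mathfrak N_{H,p}(\sigma,\omega).
\]

\subsection{Necessity of Muckenhoupt conditions and weak boundedness}

For a kernel $k$ and a point $z\in\R$ write
\[
\B(k;f,g)\equiv\iint k(x,y)f(y)g(x)\,d\sigma(y)\,d\omega(x),
\qquad
\Gamma_z(x,y)\equiv\frac{\one_{\{x\neq y\}}}{|x-z|+|y-z|},
\]
with $\Gamma_z(z,z)=0$. The next lemma is proved in Subsection \ref{sub hardy}.

\begin{lemma}[Quadratic Hardy inequality]\label{hardy}
For any countable family of points $z_i$ and functions $f_i,g_i\ge0$,
\[
\sum_i\B(\Gamma_{z_i};f_i,g_i)\lesssim\T\,\vn{f_i}{p}{\sigma}\vn{g_i}{p'}{\omega}.
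\]
\end{lemma}

It implies the last sentence of Theorem \ref{main}, as follows. Let $I$ have
center $c$.
\begin{itemize}
\item If $x\in I$ and $y\notin I$, then $|y-c|^{-1}\le2\Gamma_c(x,y)$. This gives
\eqref{muck}.
\item If $y\in I$ and $x\ne y$, then $(\ell(I)+\dist(x,I))^{-1}\le\Gamma_c(x,y)$.
When there is no common atom, the diagonal is null for $\omega\times\sigma$, and
the choice $f=\one_I$ bounds $\mathcal A_p$.
\item If $I$ and $J$ are adjacent at the point $z$, then
$|k_{\varepsilon,R}|\le\Gamma_z$ on $J\times I$. This gives weak boundedness.
\end{itemize}
The dual conditions follow by symmetry.

\section{Preliminaries}

It remains to prove Lemma \ref{hardy} and the bound $\mathfrak
N_{H,p}(\sigma,\omega)\lesssim\T$. Restricting both measures to a compact
interval $T$ does not increase $\T$, since we may replace $I_i$ by $I_i\cap T$.
Both assertions follow from their restricted versions on letting $T\uparrow\R$.
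So we assume that $\T<\infty$, and that $\sigma,\omega$ are nonzero finite
measures carried by a nondegenerate compact interval $T$. The testing conditions
then hold for unbounded intervals too.

\subsection{Vector-valued inequalities}

For $\mu\in\{\sigma,\omega\}$, let $E^\mu_Ih$ be the $\mu$-average of $h$ over
$I$. Let $M_\mu h(x)$ be the supremum of $E^\mu_I|h|$ over all intervals
$I\ni x$ of positive $\mu$-measure. Then
\begin{equation}\label{FS}
\vn{M_\mu h_i}{q}{\mu}\le C_q\vn{h_i}{q}{\mu},\qquad1<q<\infty .
\end{equation}
For Lebesgue measure and the uncentered maximal operator $M$, this is the
Fefferman-Stein inequality \cite{FeSt}. For general $\mu$, let
$\phi:(0,|\R|_\mu)\to\R$ be the nondecreasing map that pushes Lebesgue measure
forward to $\mu$. The preimage of an interval is an interval, so $(M_\mu
h)\circ\phi\le M(h\circ\phi)$, and \eqref{FS} follows with the same constant.

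\subsection{Proof of the quadratic Hardy inequality}\label{sub hardy}

Our hypotheses are unchanged by exchanging $(\sigma,p)$ with $(\omega,p')$, and
by reflecting the line. It is therefore enough to treat the part of $\Gamma_z$
where $|y-z|\le|x-z|$ and $x>z$. There $y$ lies in $I_x\equiv[2z-x,x)$. So we
must show that
\begin{equation}\label{G}
\vn{G_{z_i}f_i}{p}{\omega}\lesssim\T\,\vn{f_i}{p}{\sigma},
\qquad\text{where }G_zf(x)\equiv\frac{\one_{\{x>z\}}}{x-z}\int_{I_x}f\,d\sigma .
\end{equation}

Fix $z$. For $j\in\mathbb Z$ let $X_j\equiv\{x>z:2^j<|I_x|_\sigma\le2^{j+1}\}$,
and discard those $j$ for which $X_j$ is empty. The intervals
\[
C_j\equiv\bigcap_{x\in X_j}I_x,\qquad B_j\equiv\bigcup_{x\in X_j}I_x
\]
satisfy $2^j\le|C_j|_\sigma\le|B_j|_\sigma\le2^{j+1}$, and $B_j$ increases with
$j$. If $x\in X_j$ and $y\in C_j$, then $0<x-y\le2(x-z)$. Hence for $f\ge0$,
\begin{equation}\label{G point}
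G_zf\le4\sum_j\big(E^\sigma_{B_j}f\big)h_j,
\qquad h_j(x)\equiv\one_{X_j}(x)\int_{C_j}\frac{d\sigma(y)}{x-y},
\end{equation}
and the functions $h_j$ are carried by disjoint sets. We add an index $i$ to
these objects when $z=z_i$, and claim that for any numbers $a_{ij}$,
\begin{equation}\label{claim}
\vn{a_{ij}h_{ij}}{p}{\omega}\le2\,\T\,\vn{a_{ij}\one_{B_{ij}}}{p}{\sigma}.
\end{equation}

The truncated kernels have one sign on $X_j\times C_j$, so
$h_j\le\liminf_{n\to\infty}\one_{X_j}|H_\sigma^{1/n,n}\one_{C_j}|$. If
$\T=\T^{\glob}$, then \eqref{claim} follows from \eqref{glob} and Fatou's lemma.

Suppose instead that $\T=\T^{\loc}$ and that there is no common atom. The only
point of $X_j$ that can lie outside $B_j$ is $\max X_j$, if it exists. Form the
interval $B_j'$ by adding this point to $B_j$, unless it is an atom of $\sigma$.
Then $B_j'\setminus B_j$ is $\sigma$-null and $X_j\setminus B_j'$ is
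$\omega$-null. Let $A_j$ be the part of $B_j'$ to the right of $C_j$. It contains
$\omega$-almost all of $X_j$. Both $A_j$ and $C_j\cup A_j$ are subintervals of
$B_j'$, and for every truncation
\[
\one_{A_j}|H_\sigma\one_{C_j}|\le
\one_{C_j\cup A_j}|H_\sigma\one_{C_j\cup A_j}|+\one_{A_j}|H_\sigma\one_{A_j}| .
\]
Now \eqref{claim} follows from \eqref{loc} and Fatou's lemma.

To finish, put $Y_j\equiv B_j\setminus\bigcup_{l\le j-2}B_l$. Then
$|Y_j|_\sigma\ge2^{j-1}\ge\frac14|B_j|_\sigma$, so $\one_{B_j}\le4M_\sigma
\one_{Y_j}$. Also, no point lies in more than two of the $Y_j$. Taking
$a_{ij}=E^\sigma_{B_{ij}}f_i$ and using \eqref{FS} twice, we get
\[
\vn{a_{ij}\one_{B_{ij}}}{p}{\sigma}\lesssim\vn{a_{ij}\one_{Y_{ij}}}{p}{\sigma}
\lesssim\vn{M_\sigma f_i}{p}{\sigma}\lesssim\vn{f_i}{p}{\sigma}.
\]
Together with \eqref{G point} and \eqref{claim}, this proves \eqref{G}. \qed

\subsection{A monotone truncation}

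For $\delta>0$ let
\[
\K_\delta(x,y)\equiv\frac{\operatorname{sgn}(y-x)}{\delta+|y-x|},
\qquad P_\delta(x,y)\equiv\frac{\delta\,\one_{\{x\ne y\}}}{(\delta+|y-x|)^2},
\]
where $\operatorname{sgn}0=0$.

\begin{lemma}\label{trunc}
The kernels $\K_\delta$ satisfy \eqref{loc} and its dual with constants
$\lesssim\T$. Moreover, $\mathfrak N_{H,p}(\sigma,\omega)\lesssim\T$ provided that
\begin{equation}\label{goal}
|\B(\K_\delta;f,g)|\lesssim\T\,\fg\qquad\text{uniformly in }\delta>0 .
\end{equation}
\end{lemma}

\begin{proof}
For $r>0$ and $U_z\equiv[z-2r,z+2r]$ we have
\[
V_r(x,y)\equiv\frac1r\one_{\{0<|x-y|\le r\}}
\le3\sum_{z\in r\mathbb Z}\one_{U_z}(x)\one_{U_z}(y)\Gamma_z(x,y).
\]
No point lies in more than five of these $U_z$. So by Lemma \ref{hardy}, the
kernel $V_r$ defines an operator from $L^p(\sigma)$ to $L^p(\omega)$ of norm
$\lesssim\T$. The same is true of $P_\delta$, because
$P_\delta\le4\sum_{n\ge0}2^{-n}V_{2^n\delta}$.

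Next we have
\begin{equation}\label{compare}
|k_{\varepsilon,R}-(\K_\varepsilon-\K_R)|\lesssim P_\varepsilon+P_R .
\end{equation}
Indeed, put $t=|x-y|>0$. If $t\le\varepsilon$, then $k_{\varepsilon,R}$ and
$\K_\varepsilon-\K_R$ are both $O(1/\varepsilon)$. If $t\ge R$, they are both
$O(R/t^2)$. In between, the left side equals
$\frac{\varepsilon}{t(\varepsilon+t)}+\frac1{R+t}\le2P_\varepsilon+2P_R$.

The second assertion of the lemma follows from \eqref{compare}. For the first,
take $R>\max\{\delta,\ell(T)\}$. Then $|\K_R|\le2P_R$ on $T\times T$, so
$\K_\delta-k_{\delta,R}$ defines an operator of norm $\lesssim\T$. By the
Marcinkiewicz-Zygmund theorem this operator satisfies \eqref{loc} and its dual
with constants $\lesssim\T$, and hence so does $\K_\delta$.
\end{proof}

\emph{From now on we fix $\delta$, write $\K=\K_\delta$, and let $H_\sigma$ and
$H_\omega$ denote the operators with this bounded antisymmetric kernel.} If $x$
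and $x'$ lie strictly on the same side of $y$, then
\begin{equation}\label{mono}
\K(x,y)-\K(x',y)=\frac{x-x'}{(\delta+|x-y|)(\delta+|x'-y|)} .
\end{equation}

\subsection{The median grid}

A \emph{$\mu$-median} of an interval $Q$ is a point $m\in Q$ such that
$Q\cap(-\infty,m]$ and $Q\cap[m,\infty)$ both have $\mu$-measure at least
$\frac12|Q|_\mu$. A median always exists. Let $Z(Q)$ consist of the endpoints of
$Q$, one $\sigma$-median and one $\omega$-median. The \emph{children} of $Q$ are
\begin{enumerate}
\item the singletons $\{z\}$ with $z\in Z(Q)\cap Q$, and
\item the \emph{Whitney children}, which are the half-open intervals obtained by
cutting each component $(a,b)$ of $Q\setminus Z(Q)$ at the points
$a+2^{-n}(b-a)$ and $b-2^{-n}(b-a)$, $n\ge1$.
\end{enumerate}
The children partition $Q$, and each Whitney child $W$ satisfies
\[
\ell(W)=\dist(W,Z(Q))\le\tfrac14\ell(Q).
\]
Let $\mathcal D_0=\{T\}$, and let $\mathcal D_{k+1}$ consist of the children of
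the members of $\mathcal D_k$. A singleton is its own only child, and we regard
its copies in different generations as distinct. We write $\pi I$ for the parent
of $I$, and $J\preceq I$ if $J$ is $I$ or a descendant of $I$. By construction,
\begin{equation}\label{whitney}
\ell(J)\le4^{1-n}\dist(J,Z(Q))\qquad\text{if $J$ lies $n\ge1$ generations below $Q$.}
\end{equation}

When $|I|_\mu=0$ we set $E^\mu_Ih\equiv E^\mu_{\pi I}h$. The martingale
differences of $h$ are
\[
\D^\mu_0h\equiv(E^\mu_Th)\one_T,\qquad
\D^\mu_kh\equiv\sum_{I\in\mathcal D_k}\big(E^\mu_Ih-E^\mu_{\pi I}h\big)\one_I,
\quad k\ge1 .
\]
Burkholder's inequalities \cite{Bur}, which hold for every filtration, state that
for $1<q<\infty$,
\begin{equation}\label{burk}
\vn{\D_k^\mu h}{q}{\mu}\le C_q\Vert h\Vert_{L^q(\mu)},\qquad
\Big\Vert\sum_{k\ge1}v_k\D^\mu_kh\Big\Vert_{L^q(\mu)}\le C_q\Vert h\Vert_{L^q(\mu)},
\end{equation}
whenever $|v_k|\le1$ and $v_k$ is constant on each member of $\mathcal D_{k-1}$.

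\subsection{The Decay Lemma}

Part (2) of the next lemma is the reason for the choice of grid.

\begin{lemma}[Decay Lemma]\label{decay}
Let $Q\in\mathcal D_k$ and $n\ge0$, let $g$ be bounded, and put
$h=\one_Q\D^\omega_{k+n}g$.
\begin{enumerate}
\item If $y\notin Q$, then
\[
\Big|\int\K(x,y)h(x)\,d\omega(x)\Big|\lesssim4^{-n}\int|\K(x,y)||h(x)|\,d\omega(x).
\]
\item If $E$ is a Borel set disjoint from $Q$ and $u=\one_QH_\sigma\one_E$, then
\[
\Big|\int uh\,d\omega\Big|\lesssim4^{-n}\int\big(|u|+M_\omega u\big)|h|\,d\omega .
\]
\end{enumerate}
The same holds with $\sigma$ and $\omega$ exchanged.
\end{lemma}

\begin{proof}
We may assume that $n\ge2$ and $|Q|_\omega>0$. Let $J$ lie $n-1$ generations
below $Q$, and put $\theta=4^{2-n}\le1$. Since $\int_Jh\,d\omega=0$, we may
subtract from $\K(\cdot,y)$ or from $u$ its value at a fixed point $x'\in J$. It
thus suffices to show that for all $x,x'\in J$,
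\begin{equation}\label{osc}
|\K(x,y)-\K(x',y)|\le\theta|\K(x,y)|,\qquad
|u(x)-u(x')|\le3\theta\big(|u(x)|+2M_\omega u(x)\big).
\end{equation}
This is trivial if $J$ is a singleton, so suppose it is not. Let $m\in Z(Q)$ be
the $\omega$-median of $Q$. By \eqref{whitney}, for every $y\notin Q$,
\[
|x-x'|\le\theta|x'-y|,\qquad|x-x'|\le\theta|x-m|,\qquad|x'-m|\le2|x-m| .
\]
The first of these and \eqref{mono} give the first inequality in \eqref{osc}.
Using \eqref{mono} again,
\[
\frac{|\K(x,y)-\K(x',y)|}{|\K(x,y)-\K(m,y)|}
=\frac{|x-x'|}{|x-m|}\cdot\frac{\delta+|m-y|}{\delta+|x'-y|}
\le\frac{|x-x'|}{|x-m|}+\frac{|x-x'|}{|x'-y|}\cdot\frac{|x'-m|}{|x-m|}\le3\theta .
\]
The sign of $\K(x,y)-\K(m,y)$ is that of $x-m$, whichever side of $Q$ contains
$y$. So integration over $y\in E$ gives
\[
|u(x)-u(x')|\le3\theta\,|u(x)-u(m)| .
\]
Finally, $u$ is nondecreasing on $Q$ by \eqref{mono}. Hence $|u|\ge|u(m)|$ on one
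of the sets $Q\cap(-\infty,m]$ and $Q\cap[m,\infty)$. Since $m$ is a median,
$|u(m)|\le2E^\omega_Q|u|\le2M_\omega u(x)$.
\end{proof}

\subsection{Interactions between siblings}

For $s\ge1$, let $S_s$ be the set of pairs $(x,y)$ lying in the same member of
$\mathcal D_{s-1}$ but in different members of $\mathcal D_s$. Put
$\K^s\equiv\one_{S_s}\K$.

\begin{lemma}\label{sibling}
For any functions $f_s,g_s\ge0$,
\[
\sum_{s\ge1}\B(|\K^s|;f_s,g_s)\lesssim\T\,\vn{f_s}{p}{\sigma}\vn{g_s}{p'}{\omega}.
\]
\end{lemma}

\begin{proof}
Attach to $Q\in\mathcal D_{s-1}$ the following pairs $(z,U)$: the pairs $(z,Q)$
with $z\in Z(Q)$, and the pairs $(z,W\cup W')$ where $W,W'$ are distinct Whitney
children of $Q$ with common endpoint $z$. Each point of $Q$ lies in $U$ for at
most six of these pairs. We claim that if $x$ and $y$ lie in different children
of $Q$, then
\[
|\K(x,y)|\le\frac1{|x-y|}\le3\sum_{(z,U)}\one_U(x)\one_U(y)\Gamma_z(x,y).
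\]
If some $z\in Z(Q)$ lies in the closed interval between $x$ and $y$, or if $x$
and $y$ lie in Whitney children with common endpoint $z$, then
$|x-z|+|y-z|=|x-y|$. Otherwise a whole Whitney child $W$ lies between $x$ and
$y$. Choose $w\in\overline W$ and $z\in Z(Q)$ with $|w-z|=\ell(W)$. Then
$|x-z|+|y-z|\le|x-y|+2\ell(W)\le3|x-y|$. This proves the claim. Now apply Lemma
\ref{hardy} to the functions $f_s\one_U$ and $g_s\one_U$, indexed by all
$(s,Q,z,U)$.
\end{proof}

\section{Beginning the proof of the main theorems}

We must prove \eqref{goal}. By density and linearity we may take $f$ and $g$
continuous and nonnegative, with positive integrals. Members of $\mathcal D_N$
have length at most $4^{-N}\ell(T)$, so the conditional expectations of $f$ and
$g$ on $\mathcal D_N$ converge in norm. As the kernel is bounded, we may replace
$f$ and $g$ by these expectations for a fixed large $N$.

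Let $\mathcal D$ be the union of the generations $0,\dots,N$, and write
\[
\D_m^\sigma f=\sum_{I\in\mathcal D_m}a_I\one_I,\qquad
\D_n^\omega g=\sum_{I\in\mathcal D_n}b_I\one_I .
\]
These vanish for $m,n>N$. The functions and the kernel are bounded, the measures
are finite, and there are finitely many generations. So all the rearrangements
below involve absolutely convergent sums.

Expand $\langle H_\sigma f,g\rangle_\omega=\sum_{m,n}\B(\K;\D_m^\sigma
f,\D_n^\omega g)$. For given $m,n$ and $k=\min\{m,n\}$, the square $T\times T$ is
the disjoint union of $S_1,\dots,S_k$ and the squares $I\times I$,
$I\in\mathcal D_k$. Collect the contributions of the sets $S_s$ into one form,
and sort those of the squares according as $m=n$, $m<n$ or $m>n$. This gives
\begin{align*}
\B_{\mathrm{disj}}(f,g)&\equiv\sum_{s\ge1}\ \sum_{m,n\ge s}\B(\K^s;\D^\sigma_mf,\D^\omega_ng),\\
\B_{\mathrm{comp}}(f,g)&\equiv\sum_{I\in\mathcal D}a_Ib_I\langle H_\sigma\one_I,\one_I\rangle_\omega,\\
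\B_{\mathrm{below}}(f,g)&\equiv\sum_{I\in\mathcal D}a_I
\big\langle H_\sigma\one_I,\one_I(g-E^\omega_Ig)\big\rangle_\omega,\\
\B_{\mathrm{above}}(f,g)&\equiv-\sum_{I\in\mathcal D}b_I
\big\langle H_\omega\one_I,\one_I(f-E^\sigma_If)\big\rangle_\sigma .
\end{align*}
The below form will be split once more, so that the whole decomposition is
\[
\fbox{$\begin{array}{ccccccccc}
\langle H_\sigma f,g\rangle_\omega&=&\B_{\mathrm{below}}&+&\B_{\mathrm{above}}
&+&\B_{\mathrm{comp}}&+&\B_{\mathrm{disj}}\\
&&\downarrow&&\downarrow&&&&\\
&&\B_{\mathrm{para}}+\B_{\mathrm{stop}}&&\text{symmetric}&&&&
\end{array}$}\ .
\]
We show that each form is at most $C\,\T\,\fg$ in absolute value.

\subsection{Comparable form}

By the Cauchy-Schwarz and H\"older inequalities, local testing, and \eqref{burk},
\begin{align*}
|\B_{\mathrm{comp}}(f,g)|
&\le\vn{a_I\one_IH_\sigma\one_I}{p}{\omega}\vn{b_I\one_I}{p'}{\omega}\\
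&\lesssim\T\,\vn{\D^\sigma_mf}{p}{\sigma}\vn{\D^\omega_ng}{p'}{\omega}
\lesssim\T\,\fg .
\end{align*}

\subsection{Disjoint form}

For fixed $y$, the function $\K^s(\cdot,y)$ is the restriction of $\K(\cdot,y)$
to a union of intervals $Q\in\mathcal D_s$ that do not contain $y$. The
corresponding statement holds with the variables exchanged. Applying Lemma
\ref{decay}(1) in the variable with the larger index, we get for $i,j\ge0$,
\[
\big|\B(\K^s;\D^\sigma_{s+i}f,\D^\omega_{s+j}g)\big|
\lesssim4^{-\max\{i,j\}}\,\B\big(|\K^s|;|\D^\sigma_{s+i}f|,|\D^\omega_{s+j}g|\big).
\]
Sum over $s$ using Lemma \ref{sibling} and \eqref{burk}, and then over $i$ and
$j$:
\[
|\B_{\mathrm{disj}}(f,g)|\lesssim\sum_{i,j\ge0}4^{-\max\{i,j\}}\,\T\,\fg\lesssim\T\,\fg .
\]

\section{Decomposition of the below form}

For $I\in\mathcal D$, let $\alpha(I)$ be the least number of the form $2^j$,
$j\in\mathbb Z$, such that
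\begin{equation}\label{alpha}
\max_{L\succeq I}E^\sigma_Lf\le\alpha(I)\qquad\text{and}\qquad
\sum_{L\succeq I}a_L^2\le\alpha(I)^2 .
\end{equation}
It exists because $E^\sigma_Tf>0$, and it does not decrease as $I$ descends. Let
$\mathcal F$ consist of $T$ and all $I$ with $\alpha(I)>\alpha(\pi I)$. Let
$F(I)$ be the minimal $F\in\mathcal F$ with $F\succeq I$, so that
$\alpha(I)=\alpha(F(I))$.

For fixed $x$, the numbers $\alpha(F)$ with $x\in F\in\mathcal F$ are distinct
powers of two. None of them exceeds $2M_\sigma f(x)+2(\sum_k|\D^\sigma_kf(x)|^2)^{1/2}$.
Summing a geometric series and using \eqref{FS} and \eqref{burk}, we obtain
\begin{equation}\label{quasi}
\vn{\alpha(F)\one_F}{p}{\sigma}\lesssim\Vert f\Vert_{L^p(\sigma)} .
\end{equation}

For $I\neq T$ define
\[
d_I\equiv\begin{cases}-a_I&\text{if }I\notin\mathcal F,\\
E^\sigma_{\pi I}f&\text{if }I\in\mathcal F.\end{cases}
\]
Fix $F\in\mathcal F$ and any point $x\in F$. The intervals $I\ni x$ with
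$F(\pi I)=F$ form a chain. All of them have $I\notin\mathcal F$ and
$\alpha(I)=\alpha(F)$, except possibly the last, which then belongs to
$\mathcal F$. So the two parts of \eqref{alpha} give
\begin{equation}\label{d bound}
\sum_{I\neq T:\ F(\pi I)=F}d_I^2\,\one_I\le2\,\alpha(F)^2\,\one_F .
\end{equation}
This holds at \emph{every} point, so we may use it with either measure.

For $I\ne T$ we have the identity
\[
a_I\one_I=(E^\sigma_If)\one_{F(I)}-(E^\sigma_{\pi I}f)\one_{F(\pi I)}
+d_I\one_{F(\pi I)\setminus I},
\]
because $F(I)=F(\pi I)$ if $I\notin\mathcal F$, and $F(I)=I$ if $I\in\mathcal F$.
Since $a_T=E^\sigma_Tf$, it telescopes to
\begin{equation}\label{tele}
\sum_{I\succeq J}a_I\one_I=(E^\sigma_Jf)\one_{F(J)}
+\sum_{I\succeq J,\ I\neq T}d_I\one_{F(\pi I)\setminus I},\qquad J\in\mathcal D .
\end{equation}
For $J\in\mathcal D_k$ put $\triangle^\omega_Jg\equiv\one_J\D^\omega_{k+1}g$.
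Then $\one_I(g-E^\omega_Ig)=\sum_{J\preceq I}\triangle^\omega_Jg$ holds
$\omega$-almost everywhere. Inserting this in the below form and using
\eqref{tele}, we find
\begin{align*}
\B_{\mathrm{below}}(f,g)
&=\sum_{J\in\mathcal D}(E^\sigma_Jf)\big\langle H_\sigma\one_{F(J)},\triangle^\omega_Jg\big\rangle_\omega
+\sum_{I\ne T}d_I\big\langle H_\sigma\one_{F(\pi I)\setminus I},\one_I(g-E^\omega_Ig)\big\rangle_\omega\\
&\equiv\B_{\mathrm{para}}(f,g)+\B_{\mathrm{stop}}(f,g).
\end{align*}

\subsection{Paraproduct form}

We have
\[
\B_{\mathrm{para}}(f,g)=\sum_{F\in\mathcal F}
\big\langle\alpha(F)\one_FH_\sigma\one_F,\,g_F\big\rangle_\omega,
\qquad
g_F\equiv\sum_{J:\ F(J)=F}\frac{E^\sigma_Jf}{\alpha(F)}\triangle^\omega_Jg .
\]
By \eqref{alpha}, for any choice of signs the function $\sum_F\pm g_F$ is a
martingale transform of $g$ of the kind in \eqref{burk}. Averaging over the signs
with Khintchine's inequality gives $\vn{g_F}{p'}{\omega}\lesssim\Vert
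g\Vert_{L^{p'}(\omega)}$. Hence by local testing and \eqref{quasi},
\[
|\B_{\mathrm{para}}(f,g)|\le
\vn{\alpha(F)\one_FH_\sigma\one_F}{p}{\omega}\vn{g_F}{p'}{\omega}\lesssim\T\,\fg .
\]

\subsection{Stopping form}

Put $u_I\equiv\one_IH_\sigma\one_{F(\pi I)\setminus I}$. For $I\in\mathcal D_k$
we have $\one_I(g-E^\omega_Ig)=\sum_{n\ge1}\one_I\D^\omega_{k+n}g$. So Lemma
\ref{decay}(2), followed by the Cauchy-Schwarz and H\"older inequalities,
\eqref{FS} and \eqref{burk}, gives
\begin{align*}
|\B_{\mathrm{stop}}(f,g)|
&\lesssim\sum_{n\ge1}4^{-n}\int\sum_{k=1}^N\sum_{I\in\mathcal D_k}
|d_I|\big(|u_I|+M_\omega u_I\big)\,\one_I|\D^\omega_{k+n}g|\,d\omega\\
&\lesssim\vn{d_Iu_I}{p}{\omega}\,\Vert g\Vert_{L^{p'}(\omega)} .
\end{align*}
Now $u_I=\one_IH_\sigma\one_{F(\pi I)}-\one_IH_\sigma\one_I$. By \eqref{d bound},
\[
\sum_{I\ne T}d_I^2u_I^2\le
4\sum_{F\in\mathcal F}\big(\alpha(F)\one_FH_\sigma\one_F\big)^2
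+2\sum_{I\ne T}\big(d_I\one_IH_\sigma\one_I\big)^2 .
\]
Apply local testing to each sum, and then use \eqref{d bound} again and
\eqref{quasi}:
\[
\vn{d_Iu_I}{p}{\omega}\lesssim
\T\Big(\vn{\alpha(F)\one_F}{p}{\sigma}+\vn{d_I\one_I}{p}{\sigma}\Big)
\lesssim\T\,\Vert f\Vert_{L^p(\sigma)} .
\]
Thus $|\B_{\mathrm{stop}}(f,g)|\lesssim\T\,\fg$.

\subsection{Completion of the proof}

The grid treats the two measures alike. The above form is therefore bounded by
the argument just given, with $(\sigma,p,f)$ and $(\omega,p',g)$ exchanged. This
proves \eqref{goal}, and Lemma \ref{trunc} yields $\mathfrak
N_{H,p}(\sigma,\omega)\lesssim\T$. Together with Section \ref{nec}, this proves
Theorems \ref{main glob} and \ref{main}. \qed

\section{Concluding remarks}

\begin{remark}
Local testing also gives a characterization in the presence of common atoms, once
\eqref{muck} is added. For arbitrary locally finite measures and $1<p<\infty$,
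\[
\mathfrak N_{H,p}(\sigma,\omega)\approx\T^{\loc}
+\mathcal A_p^{\ell^2,\glob}(\sigma,\omega)+\mathcal A_{p'}^{\ell^2,\glob}(\omega,\sigma).
\]
Necessity is in Section \ref{nec}. For sufficiency, let $\T$ be the right hand
side. The only step that used more than local testing was \eqref{claim}. The part
of $h_j$ on $X_j\cap B_j$ is handled as before, with $B_j'=B_j$. What remains is
the single point $x_j=\max X_j$. For these points, apply \eqref{muck} to the
functions $a_{ij}\one_{C_{ij}}$ and to intervals centered at $x_{ij}$, and let
the lengths of the intervals tend to zero.
\end{remark}

\begin{remark}
When $p=2$, the quadratic conditions are equivalent to their one interval
versions. The argument then gives a new proof of the testing characterizations in
\cite{LaSaShUr,Lac,Hyt}. It also shows that the Muckenhoupt conditions there are
redundant when the measures have no common atom and testing is assumed on all
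intervals.
\end{remark}

\begin{remark}
The extended energy characteristics, and the two half-forms studied in
\cite[Theorem 8]{SaWi}, are defined in terms of Euclidean dyadic grids. They do
not occur in our proof, and we make no assertion about their size.
\end{remark}

\end{document}
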